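\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hn}{h^\natural}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
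\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{The quasineutral limit of the relativistic Vlasov-Maxwell system with large electromagnetic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We justify the quasineutral limit of the relativistic Vlasov-Maxwell system for electrons, set in $\TT^3\times\RR^3$, for data of finite Sobolev regularity. The momentum profile is compactly supported, Penrose stable, and monotone near the edge of its support. The fields are not prepared: the electric field has size $1/\eps$, where $\eps$ is the Debye length. We obtain uniform bounds on a time interval independent of $\eps$, and we describe the solution up to an error $O(\eps)$. In an oscillating frame, the particles obey the kinetic electron-MHD equations. The oscillations consist of Langmuir and Klein-Gordon waves, whose amplitudes solve a resonant three-wave system.
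\end{abstract}

\tableofcontents

\section{Introduction}

In the quasineutral scaling, electrons moving through a uniform background of ions are governed by the relativistic Vlasov-Maxwell system
\begin{equation}\label{VM}
\left\{\begin{aligned}
\partial_t f+v(\xi)\cdot\nabla_x f+(E+v(\xi)\times B)\cdot\nabla_\xi f&=0,\\
\partial_t B+\curl E=0,\qquad \eps^2\dv E&=\rho-1,\\
-\eps^2\partial_t E+\curl B=j,\qquad \dv B&=0.
\end{aligned}\right.
\end{equation}
The position $x$ lies in $\TT^3=(\RR/2\pi\mathbb Z)^3$ and the momentum $\xi$ in $\RR^3$. The velocity, charge and current are
$$v(\xi)=\frac{\xi}{\sqrt{1+\eps^2|\xi|^2}},\qquad \rho=\int f\,d\xi,\qquad j=\int vf\,d\xi.$$
The Debye length is $\eps$, while the plasma frequency and the speed of light both equal $1/\eps$. For a function $g(x,p)$, we write
$$\rho[g]=\int g\,dp,\qquad J[g]=\int pg\,dp,\qquad \Sigma[g]=\int p\otimes p\,g\,dp.$$
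Setting $\eps=0$ gives the kinetic electron-MHD system
\begin{equation}\label{eMHD}
\left\{\begin{aligned}
&\partial_t\sh+p\cdot\nabla_x\sh+(\sE+p\times\sB)\cdot\nabla_p\sh=0,\\
&\rho[\sh]=1,\qquad \curl\sB=J[\sh],\qquad \partial_t\sB+\curl\sE=0,\qquad \dv\sB=0.
\end{aligned}\right.
\end{equation}

This limit is singular in two ways. First, the force in \eqref{eMHD} is one derivative less regular than $\sh$, and the limit may fail in Sobolev spaces because of two-stream instabilities \cite{HKN}. Second, the energy controls only $\eps E$ and $B$, so that general solutions carry waves of frequency at least $1/\eps$ whose electric field has size $1/\eps$. The limit was recently proved for analytic data by Gagnebin, Iacobelli, Rege and Rossi \cite{GIRR}.

\subsection{Main result}

Our goal is to remove the analyticity assumption for stable profiles, without preparing the fields. For a profile $g(p)$, set
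\begin{equation}\label{def-L}
L[g](\lambda,k)=\int_{\RR^3}\frac{g(p)}{(\lambda+ik\cdot p)^2}\,dp,\qquad \Re\lambda>0.
\end{equation}
This function extends continuously to $\Re\lambda\ge0$, $(\lambda,k)\ne0$. The non-relativistic electric dispersion function of $g$ is $1+\eps^{-2}L[g]$.

Let $f_0(x,\xi)$ be compactly supported, with $\rho[f_0]=1$. We ask that there be a compact set $\cC\subset\TT^3\times\RR^3$, with slices $\cC_x$, and a continuous map $x\mapsto\bar\xi(x)\in\cC_x$, such that the following holds.
\begin{itemize}
\item {\bf (H1)} For all $x$ and $|\omega|=1$, the function $L=L[f_0(x,\cdot)](\lambda,\omega)$ has no zero in $\Re\lambda\ge0$. Moreover $L\notin(-\infty,0]$ if $\Re\lambda>0$, or if $\lambda=i\tau$ and the plane $\{\omega\cdot\xi=-\tau\}$ meets the convex hull of $\cC_x$.
\item {\bf (H2)} There is $c>0$ such that, outside $\cC$,
$$(\xi-\bar\xi(x))\cdot\nabla_\xi f_0+2f_0\le-c\,|\nabla_{x,\xi}f_0|.$$
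\end{itemize}
The first assumption is the Penrose condition \cite{Penrose} at all wave numbers, in a strict form on the core $\cC$. The second says that $f_0$ decreases near the edge of its support. Both are satisfied by
\begin{equation}\label{example}
f_0=\sqrt{\det A(x)}\;\varphi\big((\xi-\bar\xi(x))\cdot A(x)(\xi-\bar\xi(x))\big),
\end{equation}
where $\bar\xi$ and the positive definite matrix $A$ are arbitrary smooth functions. Here $\varphi$ is smooth, positive on $[0,1)$ and zero on $[1,\infty)$, with $\int\varphi(|\xi|^2)d\xi=1$, and we require $\varphi'<0$ and $\varphi/\varphi'\to0$ as the argument increases to $1$. See Lemma \ref{lem-example}. The mean velocity and the temperature may thus vary with $x$, and the temperature may be anisotropic.

To describe the waves, let $\mQ=\nabla\Delta^{-1}\dv$, $\mP=1-\mQ$, and
$$\cM=1+\curl\curl,\qquad \Omega=\cM^{1/2}=\mQ+\sqrt{1-\Delta}\,\mP.$$
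For a complex vector field $Z(x)$ and $\theta\in\RR$, put $V_\theta=\Re\,e^{i\theta\Omega}Z$ and $U_\theta=\Omega^{-1}\Im\,e^{i\theta\Omega}Z$. With $J=\curl\sB$, define
\begin{equation}\label{def-cF}
\begin{aligned}
\cF_\theta(Z,\sB)&=\dv(U_\theta\otimes J+J\otimes U_\theta)+J\times\curl U_\theta-U_\theta\times\sB\\
&\quad+U_\theta\dv U_\theta-V_\theta\dv V_\theta+\tfrac12\nabla|U_\theta|^2.
\end{aligned}
\end{equation}
We denote by $\langle\cdot\rangle$ the mean value over $\theta\in\RR$. The amplitude equation is
\begin{equation}\label{waves}
\partial_t\sZ=-i\big\langle e^{-i\theta\Omega}\Omega^{-1}\cF_\theta(\sZ,\sB)\big\rangle.
\end{equation}
Given $(f_0,V_0,B_0)$, we set $U_0=\cM^{-1}(J[f_0]-\curl B_0)$, and we equip \eqref{eMHD} and \eqref{waves} with the data
\begin{equation}\label{limit-data}
h_0(x,p)=f_0(x,p+U_0(x)),\qquad \sB_0=B_0+\curl U_0,\qquad \sZ_0=V_0+i\Omega U_0.
\end{equation}

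\begin{theorem}\label{theo-main}
There is an integer $n_0$ such that the following holds for $n\ge n_0$. Let $(f_0,V_0,B_0)\in H^{n+3}$, with $f_0$ as above satisfying {\bf (H1), (H2)}. Let $(f_0^\eps,E_0^\eps,B_0^\eps)_{0<\eps\le1}$ be data that satisfy the two divergence constraints in \eqref{VM}. Suppose that, for some $M$, the function $f^\eps_0$ is supported in $\{|\xi|\le M\}$ and
\begin{equation}\label{data}
\|f_0^\eps-f_0\|_{H^{n+3}}+\|\eps E_0^\eps-V_0\|_{H^{n+3}}+\|B_0^\eps-B_0\|_{H^{n+3}}\le M\eps.
\end{equation}
Then there are $T,\eps_0,C>0$, depending only on $n$, $M$ and $(f_0,V_0,B_0)$, with the following properties.
\begin{enumerate}
\item For $\eps\le\eps_0$, the solution of \eqref{VM} exists on $[0,T]$, $f^\eps$ is supported in $\{|\xi|\le C\}$, and
\begin{equation}\label{uniform}
\sup_{[0,T]}\|(f^\eps,\eps E^\eps,B^\eps)\|_{H^n}\le C.
\end{equation}
\item The problem \eqref{eMHD}, \eqref{waves}, \eqref{limit-data} has a unique solution with $\sh,\sZ\in L^\infty(0,T;H^n)$ and $\sh$ compactly supported.
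\item With $U^{osc}=\Omega^{-1}\Im\,e^{it\Omega/\eps}\sZ$, we have on $[0,T]$
\begin{equation}\label{rate}
\|f^\eps-\sh(t,x,\xi-U^{osc})\|_{L^2}+\|\eps E^\eps-\Re\,e^{it\Omega/\eps}\sZ\|_{L^2}+\|B^\eps-\sB+\curl U^{osc}\|_{L^2}\le C\eps.
\end{equation}
\end{enumerate}
\end{theorem}

No smallness is assumed. For any smooth $V_0$ and any smooth divergence-free $B_0$, the data $((1+\eps\dv V_0)f_0,V_0/\eps,B_0)$ are admissible. The perturbation $f_0^\eps-f_0$ need not satisfy any stability condition. On the other hand, the result is local in time, as in \cite{GIRR,HKR}, and the compactness of the momentum support is used throughout. We have not tried to optimize $n_0$.

\subsection{Wave structure}

The field $\mQ\sZ$ is the amplitude of the Langmuir waves, which have frequency $1/\eps$. The field $\mP\sZ$ is the amplitude of the transverse waves, which have the Klein-Gordon frequencies $\sqrt{1+|k|^2}/\eps$. By Theorem \ref{theo-main}, the waves modify the initial data of the slow system through \eqref{limit-data}, but they do not act on it afterwards.

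The two families of waves do exchange energy with each other, through the quadratic terms in \eqref{def-cF}. For instance, take $f_0=\varphi(|\xi|^2)$, $B_0=0$ and $V_0=\nabla(\cos x_1+\cos(x_2+x_3))$. Only Langmuir waves are present at $t=0$, and $\mP\cF_\theta=-\cos2\theta\;\mP(V_0\dv V_0)$. The field $V_0\dv V_0$ contains the term $(1,\frac12,\frac12)\sin(x_1+x_2+x_3)$, which is not a gradient and has $\sqrt{1+|k|^2}=2$. Hence $\partial_t\mP\sZ(0)\neq0$: the plasma emits radiation of order one at twice the plasma frequency.

Let us explain the proof. With frozen coefficients, $\dv E$ solves an equation of symbol $\eps^2+L$. When $\lambda$ is imaginary and the phase velocity exceeds that of all particles, $L$ is negative. The symbol thus vanishes on the imaginary axis for $|k|$ up to a threshold of order $1/\eps$, above which the Langmuir waves are damped. This rules out the ellipticity argument used for ions in \cite{HKR}.

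This picture was described by Han-Kwan, Nguyen and Rousset \cite{HKNR} for the Vlasov-Maxwell system linearized around homogeneous equilibria. We take three ideas from their work.
\begin{itemize}
\item The distribution function is shifted in momentum by a vector potential.
\item The field is split into Langmuir waves, Klein-Gordon waves and a remainder.
\item Near the threshold, the dispersion function is studied from the closed right half-plane, where its imaginary part has a sign.
\end{itemize}
We turn the last of these into an energy estimate that survives variable coefficients. The square root $\nu=L^{-1/2}$ satisfies $\Re\nu\gtrsim\Re\lambda$. Therefore $\nu(\eps^2+L)=\eps^2\nu+\nu^{-1}$ has positive real part on both sides of the threshold, and the sharp G\aa rding inequality applies. The resulting estimate is one derivative weaker than an elliptic one. That derivative is recovered by a nonlinear version of the shift, whose transverse part turns out to be one derivative smoother than its longitudinal part.

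\subsection{Quasineutral limits and related results}

For the Vlasov-Poisson system for electrons, Grenier \cite{Gre96} proved the limit for analytic data and described the Langmuir waves. Exponentially small rough perturbations were allowed in \cite{HKI}. Data converging to a Dirac mass in velocity, for which the limit is a fluid equation, were treated in \cite{Brenier,Masmoudi}, and in \cite{BMP,PSR} for the Vlasov-Maxwell system. In dimension one, see \cite{HKH} for data near homogeneous equilibria, and \cite{Gre99} for a sketch concerning one-bump profiles. For ions, where there are no plasma oscillations, Han-Kwan and Rousset \cite{HKR} proved the limit for Penrose stable Sobolev data. They left open the case of electrons, where instabilities and fast waves are both present. We refer to \cite{Iac} for a recent survey.

The closest result for \eqref{VM} is \cite{GIRR}, where the limit and its oscillatory correctors are obtained in analytic regularity. We know of no published result that gives a kinetic limit for inhomogeneous Sobolev data.

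Several of our tools are borrowed. The averaging estimate of Appendix \ref{sec-K} and the use of pseudodifferential operators with a parameter come from \cite{HKR}. The treatment of all top-order derivatives as one transport system follows \cite{HK}. The filtering of the waves is Schochet's method \cite{Schochet}, and the multiplier $\nu$ plays the role of a Kreiss symmetrizer \cite{Kreiss}.

\subsection{Organization of the paper}

The proof has three parts.

\medskip\noindent{\bf I.} In Section \ref{sec-shift}, we introduce the shifted distribution function and a bootstrap assumption. We show that this function stays within $O(\eps)$ of a {\bf reference profile} that is smooth in time.

\medskip\noindent{\bf II.} In Section \ref{sec-FL}, we prove that the reference profile is {\bf spectrally stable} for a short time. We deduce a {\bf resolvent estimate} with variable coefficients, uniform in $\eps$.

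\medskip\noindent{\bf III.} In Section \ref{sec-uniform}, we reduce the top-order derivatives of the density to this linear problem, which gives the {\bf uniform bounds}. The {\bf convergence} is proved in Section \ref{sec-conv}.

\medskip\noindent Two appendices collect the facts on averaging operators and on pseudodifferential calculus.

\section{The shifted distribution function}\label{sec-shift}

We drop the superscript $\eps$. Implicit constants depend only on $n$, $M$ and $(f_0,V_0,B_0)$. A function is called \emph{smooth} if its derivatives in $(x,p)$, up to a large fixed order, are bounded uniformly in $t$ and $\eps$, locally in $p$. It is \emph{smoothly $O(\eps)$} if it is $\eps$ times a smooth function. Each step below needs, and loses, a number of such derivatives that does not depend on $n$. This determines $n_0$.

\subsection{Reformulation of the Vlasov-Maxwell system}

Define
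$$V=\eps E,\qquad U=\cM^{-1}(j-\curl B),\qquad b=B+\curl U,\qquad W=V+i\Omega U,$$
and
$$h(t,x,p)=f(t,x,p+U(t,x)).$$
Let $\bm=(\rho,j,\Pi,S,R)$ be the list of moments given by
$$\Pi=\int v\otimes v\,f\,d\xi,\qquad S=\frac1\eps\int(\nabla_\xi v-I)f\,d\xi,\qquad RB=\int\nabla_\xi v\,(v\times B)f\,d\xi.$$
Each component of $\bm$ has the form
\begin{equation}\label{form-m}
\int(\chi_0+\eps\chi_\eps)(\xi)f\,d\xi,
\end{equation}
where $\chi_0$ is a polynomial and $\chi_\eps$ is bounded in $C^\infty_{loc}$. Finally, we set
\begin{equation}\label{def-F}
F=\dv\Pi-V\dv V-SV-RB,\qquad G=\cM^{-1}F,\qquad \Phi=-\Delta^{-1}\dv F,
\end{equation}
and
$$\Theta=\Phi+\tfrac12|U|^2,\qquad \ba=(U,\Theta,\mP G,b).$$

\begin{lemma}\label{lem-reform}
We have $b=\cM^{-1}(B+\curl j)$, $\mQ U=\mQ j$, and
\begin{gather}
\partial_tj=E-F,\qquad \eps\partial_tV=-\cM U,\qquad \partial_tU=E-G,\qquad \partial_tb=-\curl G,\label{eq-fields}\\
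\partial_tW=\tfrac i\eps\Omega W-i\Omega^{-1}F.\label{eq-W}
\end{gather}
Moreover $\partial_th+\bX\cdot\nabla_{x,p}h=0$, with the divergence-free vector field
\begin{equation}\label{def-X}
\bX=\big(v,\ \mP G+v\times b-\nabla\Theta-(v_l-U_l)\nabla U_l\big),\qquad v=v(p+U).
\end{equation}
\end{lemma}

\begin{proof}
The first two identities follow from the definitions. We multiply the Vlasov equation by $v$, integrate, and use $\rho E=E+V\dv V$. This gives $\partial_tj=E-F$. Amp\`ere's law reads $\eps\partial_tV=-\cM U$. By Faraday's law, $\partial_t\cM U=\cM E-F$. The equations for $b$ and $W$ follow.

Along a characteristic, $p=\xi-U$ satisfies
$$\dot p=E+v\times B-\partial_tU-v\cdot\nabla U=G+v\times b-v_l\nabla U_l,$$
and $\mQ G=-\nabla\Phi$. The field $\bX$ is divergence free because $v$ is a gradient in $\xi$.
\end{proof}

\subsection{The bootstrap assumption}

For fixed $\eps$, the system \eqref{VM} has a unique local solution in $H^{n+3}$ with bounded momentum support; see e.g. \cite{Wollman}. By the usual energy estimates, this solution persists as long as its $H^n$ norm and its support remain bounded. We assume that on $[0,T]$, with $T\le1$,
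\begin{equation}\label{boot}
\operatorname{supp}h\subset\{|p|\le R_0\},\qquad \|h\|_{H^n}+\|W\|_{H^n}+\|b\|_{H^n}\le R_0,\qquad \|(\bm,V)\|_{L^2(0,T;H^{n+1})}\le1.
\end{equation}
The constant $R_0$ is chosen so that the first two conditions hold at $t=0$ with $R_0-1$ in its place. It suffices to improve \eqref{boot} when $T$ and $\eps$ are below thresholds that depend only on $n$, $M$ and $(f_0,V_0,B_0)$.

\begin{lemma}\label{lem-basic}
Under \eqref{boot}, we have on $[0,T]$
\begin{gather}
\|(f,\bm,\ba)\|_{H^n}+\|F\|_{H^{n-1}}+\|(\mP V,B)\|_{H^{n+1}}+\|\mP U\|_{H^{n+2}}\lesssim1,\label{bd-basic}\\
\|\ba\|_{H^{n+1}}\lesssim1+\|(\bm,V)\|_{H^{n+1}},\qquad \eps\|\ba\|_{H^{n+2}}\lesssim1+\|(\bm,V)\|_{H^{n+1}}+\eps\|\bm\|_{H^{n+2}}.\label{bd-a}
\end{gather}
If $T$ is small, the first two conditions in \eqref{boot} hold with $R_0-\frac12$.
\end{lemma}

\begin{proof}
The fields $V$, $U$ and $B=b-\curl U$ are bounded in $H^n$. By composition, so are $f$ and $\bm$. Hence $\|F\|_{H^{n-1}}\lesssim1$ and $\|F\|_{H^n}\lesssim1+\|(\bm,V)\|_{H^{n+1}}$.

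On the range of $\mP$, the operator $\Omega^{-1}$ gains one derivative. Thus \eqref{eq-W} gives
$$\|\mP W(t)\|_{H^{n+1}}\lesssim1+\int_0^t\|F\|_{H^n}\,ds\lesssim1.$$
Since $\|b\|_{H^{s+1}}\lesssim\|B\|_{H^{s-1}}+\|j\|_{H^s}$, we obtain \eqref{bd-basic}. For \eqref{bd-a}, we use in addition $\mQ U=\mQ j$ and $\eps V\dv V=(\rho-1)V$.

The $H^n$ energy estimate for \eqref{def-X} gives $\frac d{dt}\|h\|_{H^n}\lesssim1+\|\ba\|_{H^{n+1}}$. Together with \eqref{eq-fields} and \eqref{eq-W}, this shows that the norms in the second condition increase by $O(\sqrt T)$. The support grows by $O(T)$.
\end{proof}

\subsection{The reference profile}

Let $\bar B$ be the mean of $B_0$, and put
$$\sB[g]=\bar B+\curl(-\Delta)^{-1}J[g],\qquad \sE[g]=\cM^{-1}\big(\dv\Sigma[g]-J[g]\times\sB[g]\big).$$
Taking the first moment of the Vlasov equation, we see that \eqref{eMHD} is equivalent to
\begin{equation}\label{eMHD2}
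\partial_t\sh+\cN(\sh)=0,\qquad \cN(g):=p\cdot\nabla_xg+(\sE[g]+p\times\sB[g])\cdot\nabla_pg,
\end{equation}
together with the constraints $\rho[\sh]=1$ and $\curl\sB[\sh]=J[\sh]$.

\begin{lemma}\label{lem-average}
Assume \eqref{boot}, and let $Z=e^{-it\Omega/\eps}W$. Up to errors $O(\eps)$ in $L^\infty(0,T;H^{n-12})$, we have $\rho[h]=1$, $b=\sB[h]$, $\curl\sB[h]=J[h]$, and
\begin{equation}\label{averaged}
h(t)=h_0-\int_0^t\cN(h)\,ds,\qquad Z(t)=\sZ_0-i\int_0^t\big\langle e^{-i\theta\Omega}\Omega^{-1}\cF_\theta(Z,\sB[h])\big\rangle\,ds.
\end{equation}
\end{lemma}

\begin{proof}
We first compute modulo $O(\eps)$, writing $J=J[h]$. We have $\rho=1$, $v=p+U$, $S=0$ and $j=J+U$. The identity $\cM U=j-\curl B$ becomes $\curl b=J$, whence $b=\sB[h]$. Next,
$$\Pi=\Sigma[h]+U\otimes J+J\otimes U+U\otimes U,\qquad RB=(J+U)\times(b-\curl U).$$
Since $U\cdot\nabla U+U\times\curl U=\frac12\nabla|U|^2$, we get
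$$F=\cM\sE[h]+\cF_{t/\eps}(Z,\sB[h]).$$
Therefore
$$\partial_t(h,Z)=\mathcal R(t/\eps,h,Z)+O(\eps),$$
where $\mathcal R(\theta,\cdot)$ is a polynomial map that loses one derivative.

Let us compute $\langle\mathcal R\rangle$. The terms that are linear in $U_\theta$ have mean zero. Moreover
\begin{equation}\label{dtheta}
\partial_\theta U_\theta=V_\theta,\qquad \partial_\theta V_\theta=-\cM U_\theta,
\end{equation}
so that $V_\theta\dv V_\theta-U_\theta\dv U_\theta=\partial_\theta(U_\theta\dv V_\theta)$ has mean zero. Thus $\cM^{-1}\langle\cF_\theta\rangle=\frac12\nabla\langle|U_\theta|^2\rangle$, and this cancels the mean of $-v_l\nabla U_l$ in the force. In the equation for $Z$, the term $e^{-i\theta\Omega}\Omega\sE[h]$ has mean zero. This shows that $\langle\mathcal R\rangle$ is the integrand in \eqref{averaged}.

Expanded in Fourier series in $x$, $\mathcal R$ is a sum of terms that oscillate like $e^{i\varpi\theta}$. Here $\varpi=\sum\pm\omega_l$ has at most three summands, each equal to $1$ or to some $\sqrt{1+|k|^2}$. Such a $\varpi$ is an algebraic integer of degree at most $8$, whose conjugates are bounded by $\sum\omega_l$. If $\varpi\ne0$, it follows that $|\varpi|\ge(\sum\omega_l)^{-7}$.

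Dividing the terms with $\varpi\neq0$ by $i\varpi$, we obtain a primitive $\mathcal R_1$ in $\theta$ of $\mathcal R-\langle\mathcal R\rangle$. It is a polynomial map that loses at most eight derivatives, uniformly in $\theta$. Since $\partial_t(h,Z)$ is bounded in $H^{n-1}$,
$$(\mathcal R-\langle\mathcal R\rangle)(t/\eps,h,Z)=\frac d{dt}\big[\eps\mathcal R_1(t/\eps,h,Z)\big]+O(\eps).$$
We integrate in time and use \eqref{data}.
\end{proof}

\begin{proposition}\label{prop-ref}
Assume \eqref{boot}. There are fields $E^\natural,B^\natural$ on $\RR\times\TT^3$, smooth in $(t,x)$ with bounds independent of $T$, such that the solution of
\begin{equation}\label{def-hn}
\partial_t\hn+p\cdot\nabla_x\hn+(E^\natural+p\times B^\natural)\cdot\nabla_p\hn=0,\qquad \hn(0)=h_0,
\end{equation}
is smooth in $(t,x,p)$ for $|t|\le1$. On $[0,T]$, the functions
$$h-\hn,\qquad \rho[\hn]-1,\qquad E^\natural-\sE[\hn],\qquad B^\natural-\sB[\hn]$$
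are smoothly $O(\eps)$.
\end{proposition}

\begin{proof}
Let $h^{(0)}=h$ and $h^{(l+1)}=h_0-\int_0^t\cN(h^{(l)})\,ds$. By \eqref{averaged} and induction, $h^{(l)}-h=O(\eps)$ in $L^\infty H^{n-12-l}$, and $h^{(l)}$ is bounded in $C^l([0,T];H^{n-l})$. We fix $l$ large and take $E^\natural=\sE[h^{(l)}]$ and $B^\natural=\sB[h^{(l)}]$ on $[0,T]$. We extend these fields by their Taylor polynomials at $t=0$ and $t=T$, multiplied by a fixed cutoff.

Let $r$ be the error in the first identity of \eqref{averaged}. Then $h-r$ has initial value $h_0$ and solves \eqref{def-hn} up to a source that is smoothly $O(\eps)$. The linear transport estimates give the claim on $h-\hn$, and the other claims follow from it.
\end{proof}

\section{Fourier-Laplace stability analysis}\label{sec-FL}

We write $\lambda=\gamma+i\tau$, $\zeta=(\gamma,\tau,k)$ and $\rho^\natural=\rho[\hn]$. The symbol classes $S^m$, the operators $\Op$ and the norms $\|\cdot\|_s$ are defined in Appendix \ref{sec-psi}.

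\subsection{The electric dispersion function}

With $\widehat g(\eta)=\int e^{-ip\cdot\eta}g\,dp$, we have
$$L[g]=\int_0^\infty e^{-\lambda s}s\,\widehat g(sk)\,ds,\qquad \int\frac{g(p)}{\lambda+ik\cdot p}\,dp=\int_0^\infty e^{-\lambda s}\widehat g(sk)\,ds.$$
The next lemma is proved as in \cite[Section 2.4]{HKNR}.

\begin{lemma}\label{lem-symbol}
Let $\psi$ be a Schwartz function and $l\in\mathbb N$. The function $\int_0^\infty e^{-\lambda s}s^l\psi(sk)\,ds$ is homogeneous of degree $-1-l$ in $\zeta$. On the half-sphere $\{|\zeta|=1,\ \gamma\ge0\}$, each of its derivatives is bounded in terms of finitely many seminorms of $\psi$.
\end{lemma}

\begin{proof}
The derivatives are integrals of the same type, with larger $l$. It thus suffices to bound the integral itself. This is immediate if $|k|\ge\frac12$. Otherwise $|\lambda|\ge\frac12$, and we integrate by parts $l+2$ times in $s$. The boundary terms are bounded, and $\int_0^\infty|\partial_s^{l+2}(s^l\psi(sk))|\,ds\lesssim|k|$.
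\end{proof}

For $|\omega|=1$, let $g_\omega(s)$ be the integral of $g$ over the plane $\{\omega\cdot p=s\}$. An integration by parts and Plemelj's formula give
\begin{equation}\label{plemelj}
L[g](\lambda,\omega)=-i\int\frac{g_\omega'(s)}{\lambda+is}\,ds,\qquad \Im L[g](i\tau,\omega)=-\pi g_\omega'(-\tau).
\end{equation}

\begin{lemma}\label{lem-example}
The profiles \eqref{example} satisfy {\bf (H1), (H2)}.
\end{lemma}

\begin{proof}
Let $\sigma$ be the argument of $\varphi$ in \eqref{example}, and take $\cC=\{\sigma\le\sigma_0\}$ with $\sigma_0<1$ close to $1$. The left side in (H2) is $2\sqrt{\det A}\,(\sigma\varphi'+\varphi)$, while $|\nabla f_0|\lesssim\varphi+|\varphi'|$. Hence (H2) holds.

An affine change of $\xi$ reduces (H1) to the case $g=\varphi(|\xi|^2)$. Then $g_\omega'(s)=-2\pi s\varphi(s^2)$, and \eqref{plemelj} gives
$$\lambda L=2\pi\int\frac{s^2\varphi(s^2)}{\lambda+is}\,ds.$$
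The real part is positive if $\Re\lambda>0$, or if $\lambda=i\tau$ with $0<|\tau|<1$. In these cases $L\notin(-\infty,0]$. Finally, $L=2\pi\int\varphi(s^2)\,ds>0$ at $\lambda=0$, and $L=-\int g_\omega(s)(\tau+s)^{-2}ds<0$ at $\lambda=i\tau$ with $|\tau|\ge1$.
\end{proof}

\subsection{Spectral stability}

Since $L$ is negative on part of the imaginary axis, (H1) is not an open condition. Assumption (H2) ensures that stability persists along the flow nonetheless.

\begin{proposition}\label{prop-stable}
There is $T_1>0$, independent of $T$ and $\eps$, such that the following holds for $|t|\le T_1$ and $x\in\TT^3$. The function $L=L[\hn(t,x,\cdot)]$ satisfies $|L|\gtrsim|\zeta|^{-2}$ for $\gamma\ge0$. The continuous square root $\nu$ of $1/L$ that equals $\lambda/\sqrt{\rho^\natural}$ at $k=0$ satisfies
\begin{equation}\label{Re-nu}
\Re\nu\ge\gamma/2.
\end{equation}
\end{proposition}

\begin{proof}
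The profile $h_0$ satisfies (H1) and (H2), with $\cC$ and $\bar\xi$ translated by $-U_0$. We keep the same notation for the translates. At $t=0$, $L$ has no zero on the compact half-sphere, since $L=\lambda^{-2}$ at $k=0$. As $L$ is Lipschitz in $t$, the lower bound persists for small $|t|$. The half-sphere is contractible, so $\nu$ is well defined and as regular as $L$. It is homogeneous of degree one, and hence
\begin{equation}\label{nu-infty}
\nu=\lambda/\sqrt{\rho^\natural}+O(|k|).
\end{equation}
We may assume that $k=\omega$ is a unit vector. We first prove that $\Re\nu\ge0$ when $\lambda=i\tau$.

\medskip\noindent{\bf Case 1: the core.}
Let $\cC^\eta$ be the closed $\eta$-neighborhood of $\cC$. Let $\Gamma_\eta$ be the compact set of $(x,\omega,\tau)$ such that $\{\omega\cdot p=-\tau\}$ meets the convex hull of $\cC^\eta_x$. These sets decrease to $\Gamma_0$ as $\eta\to0$.

At $t=0$, (H1) and \eqref{nu-infty} show that $\nu$ is the principal square root in $\Re\lambda>0$. By (H1) again, $\Re\nu>0$ on $\Gamma_0$. By compactness, $\Re\nu>0$ on $\Gamma_\eta$ for some fixed $\eta>0$ and all small $|t|$.

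\medskip\noindent{\bf Case 2: the edge.}
We have $\hn(t)=h_0\circ\mathcal T_t$, where the backward flow $\mathcal T_t$ is $O(t)$ close to the identity in $C^1$ on bounded sets. For small $|t|$, it maps the complement of $\cC^\eta$ into that of $\cC$. By (H2), we get outside $\cC^\eta$
$$(p-\bar\xi(x))\cdot\nabla_p\hn+2\hn\le(-c+o(1))\,|\nabla h_0|\circ\mathcal T_t\le0,$$
where $o(1)$ refers to $t\to0$. If the plane $\{\omega\cdot p=s\}$ misses $\cC_x^\eta$, an integration by parts along this plane gives
$$(s-\omega\cdot\bar\xi)\,(\hn_\omega)'(s)=\int_{\omega\cdot p=s}\big((p-\bar\xi)\cdot\nabla_p\hn+2\hn\big)\le0.$$

For fixed $(x,\omega)$, the values of $\tau$ in Case 1 form an interval $[\tau_-,\tau_+]$ that contains $-\omega\cdot\bar\xi$. For $\tau>\tau_+$, the last inequality and \eqref{plemelj} yield $\Im L\le0$, that is $\Im\nu^2\ge0$. Thus $\nu$ lies in the first or in the third closed quadrant. It is continuous and nonzero, and $\Im\nu>0$ for large $\tau$ by \eqref{nu-infty}. Hence it lies in the first quadrant. In the same way, $\nu$ lies in the fourth quadrant for $\tau<\tau_-$.

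\medskip
The function $\Re(\nu-\lambda/\sqrt{\rho^\natural})$ is harmonic in $\Re\lambda>0$, bounded by \eqref{nu-infty}, and nonnegative on the boundary. It is therefore nonnegative. Since $\rho^\natural\le4$ for small $|t|$, we obtain \eqref{Re-nu}.
\end{proof}

\subsection{Resolvent estimate}

From now on $T\le T_1/2$. We fix a function $\vartheta:\RR\to[-T_1,T_1]$, with bounded derivatives, such that $\vartheta(t)=t$ on $[0,T_1/2]$. In all symbols, $\hn$ is evaluated at time $\vartheta(t)$. By Lemma \ref{lem-symbol} and Proposition \ref{prop-stable},
$$L\in S^{-2},\qquad 1/L\in S^2,\qquad \nu\in S^1,\qquad 1/\nu\in S^{-1}.$$
We denote by $\|\cdot\|_{L^2_\gamma H^s}$ the norm of $e^{-\gamma t}u$ in $L^2(0,T;H^s(\TT^3))$.

\begin{proposition}\label{prop-resolvent}
There is $\gamma_0\ge1$ such that the following holds for $\gamma\ge\gamma_0$ and $\eta\ge0$. Let $z,r_1,r_2\in L^2((0,T)\times\TT^3)$, extended by zero, satisfy for $t<T$
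\begin{equation}\label{two-eqs}
-\eta^2\Delta z+\Op(|k|^2L)z=r_1,\qquad \eta^2\partial_t^2z+\Op(\lambda^2L)z=r_2.
\end{equation}
If $\eta>0$, there is a function $z^e$ on $\RR\times\TT^3$, equal to $z$ for $t<T$, such that
\begin{equation}\label{bd-resolvent}
\gamma\big(\eta\|z^e\|_0+\|z^e\|_{-1}\big)\lesssim\|(r_1,r_2)\|_{L^2_\gamma L^2}.
\end{equation}
If $\eta=0$, then $\|z\|_{L^2_\gamma L^2}\lesssim\|(r_1,r_2)\|_{L^2_\gamma L^2}$. The constants do not depend on $\gamma$, $\eta$ or $T$.
\end{proposition}

\begin{proof}
We first combine the two equations. Let
$$m_1=\int_0^\infty e^{-\lambda s}s\,(3-|sk|^2)e^{-|sk|^2/2}\,ds,\qquad m_2=\int_0^\infty e^{-\lambda s}s\,e^{-|sk|^2/2}\,ds.$$
These are causal symbols in $S^{-2}$. Two integrations by parts give $|k|^2m_1+\lambda^2m_2=1$. Hence, for $t<T$,
$$(\eta^2+\cB)z=r:=\Op(m_1)r_1+\Op(m_2)r_2,$$
where
$$\cB=\Op(m_1)\Op(|k|^2L)+\Op(m_2)\Op(\lambda^2L).$$
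The operator $\cB$ is causal, $\cB-\Op(L)$ has order $-3$, and $\|r\|_2\lesssim\|(r_1,r_2)\|_{L^2_\gamma L^2}$.

If $\eta=0$, we apply the causal operator $\Op(1/L)$. The operator $\Op(1/L)\cB-1$ is causal and has order $-1$, so its norm for $\|\cdot\|_0$ is $O(1/\gamma)$. A Neumann series concludes.

Let now $\eta>0$. By \eqref{Re-nu}, we have $\Re\nu^{-1}=|\nu|^{-2}\Re\nu\ge c_1\gamma|\zeta|^{-2}$ for some $c_1>0$. We apply the sharp G\aa rding inequality to $\nu-\gamma/2\in S^1$ and to $\nu^{-1}-c_1\gamma|\zeta|^{-2}\in S^{-1}$. Since $\Op(\nu)\cB-\Op(\nu^{-1})$ has order $-2$, we get, when $\|u\|_2<\infty$,
$$\Re\big(\Op(\nu)(\eta^2+\cB)u,u\big)_0\ge\eta^2(\gamma/2-C)\|u\|_0^2+(c_1\gamma-C)\|u\|_{-1}^2.$$
The left side is at most $C\|(\eta^2+\cB)u\|_2\|u\|_{-1}$. Therefore, for large $\gamma$,
\begin{equation}\label{coercive}
\gamma\big(\eta\|u\|_0+\|u\|_{-1}\big)\lesssim\|(\eta^2+\cB)u\|_2.
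\end{equation}

It remains to localize in time. Let $\|u\|_0<\infty$ and $q=(\eta^2+\cB)u$. The function $u'=u-\eta^{-2}q=-\eta^{-2}\cB u$ has finite norm $\|u'\|_2$ and solves $(\eta^2+\cB)u'=-\eta^{-2}\cB q$. By \eqref{coercive},
$$\|u\|_0\lesssim(\eta^{-2}+\eta^{-3})\|q\|_0.$$
For large $\eta$, the operator $\eta^2+\cB$ is invertible on $e^{\gamma t}L^2$. It is also invertible on each closed subspace of functions that vanish for $t<t_0$. By the method of continuity, both facts hold for all $\eta>0$, so that the inverse is causal. Thus $z^e=(\eta^2+\cB)^{-1}r$ coincides with $z$ for $t<T$. Since $\|z^e\|_2<\infty$, the estimate \eqref{coercive} applies to it.
\end{proof}

\section{Uniform estimates}\label{sec-uniform}

In this section we assume \eqref{boot} and set
$$Y=\|(\bm,V)\|_{L^2_\gamma H^{n+1}}+\eps\|\bm\|_{L^2_\gamma H^{n+2}}+\sqrt T.$$
We write $O(Y)$ for a function whose $L^2_\gamma L^2$ norm is at most $CY$, with $C$ independent of $\gamma\ge1$. This applies to any function that is bounded in $L^\infty_tL^2$. By Lemma \ref{lem-basic}, it also applies to the derivatives of $\ba$ of order at most $n+1$, and to those of $\eps\ba$ and $\mP U$ of order at most $n+2$.

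\subsection{Transport in the oscillating frame}

Let $\Xi_t$ be the flow of $U$, defined by $\partial_t\Xi_t=U(t,\Xi_t)$ and $\Xi_0(y)=y$. By \eqref{eq-fields},
$$\frac d{dt}\Big[\Xi_t+\eps(\cM^{-1}V)(t,\Xi_t)\Big]=\eps\,(U\cdot\nabla\cM^{-1}V)(t,\Xi_t).$$
Hence $\Xi_t(y)-y$ is smoothly $O(\eps)$. We write $\widetilde q(t,y)=q(t,\Xi_t(y))$. For an amplitude $c(t,s,y,w)$, we define the averaging operator
\begin{equation}\label{def-K}
K_cq(t,y)=\int_0^t\!\int_{\RR^3}c(t,s,y,w)\,q(s,y-(t-s)w)\,dw\,ds.
\end{equation}
Suppose that $c$ does not depend on $s$. Then $K_c$ has symbol $\int c\,(\lambda+ik\cdot w)^{-1}dw$, and
\begin{equation}\label{ibp}
K_c\,\partial_tq+K_{cw}\cdot\nabla q=q(t,y)\int c\,dw-\int c(t,y,w)\,q(0,y-tw)\,dw.
\end{equation}

\begin{lemma}\label{lem-transport}
Let $\cG(t,x,p)$ be a vector-valued solution of
$$(\partial_t+\bX\cdot\nabla_{x,p})\cG+\mathcal A\cG=c\,q(t,x)+c'q'(t,x)+r.$$
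Here $\mathcal A,c,c'$ are smooth matrices, and $\cG,c,c',r$ are supported in a fixed ball in $p$. Let
$$\mathcal E=\|q'\|_{L^2_\gamma H^{-1}}+\sqrt T\big(\|\cG(0)\|_{L^2}+\|r\|_{L^1_tL^2}\big).$$
If $T$ and $\eps$ are small, then for every smooth $\chi(t,x,p)$,
\begin{equation}\label{tr1}
\Big\|\int\chi\cG\,dp\Big\|_{L^2_\gamma L^2}\lesssim\|q\|_{L^2_\gamma H^{-1}}+\mathcal E.
\end{equation}
Assume moreover that $\chi=\chi(p)$, and that $c-c^\natural$ is smoothly $O(\eps)$, where $c^\natural$ and $\partial_tc^\natural$ are smooth and supported in a fixed ball. Then
\begin{equation}\label{tr2}
\Big\|\Big(\int\chi\cG\,dp\Big)\circ\Xi-K_{\chi(w)c^\natural(t,y,w)}\widetilde q\,\Big\|_{L^2_\gamma L^2}\lesssim\|q\|_{L^2_\gamma H^{-2}}+\eps\|q\|_{L^2_\gamma H^{-1}}+\mathcal E.
\end{equation}
The same holds with $\eps=0$ and $\Xi_t=\mathrm{Id}$ if $\bX$ is replaced by a smooth divergence-free field whose first component is $p$.
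\end{lemma}

\begin{proof}
Let $(X(s),P(s))$ be the characteristic that passes through $(\Xi_t(y),p)$ at time $t$. Let $\mathcal U(t,s)$ be the propagator of $\frac d{ds}+\mathcal A$ along it. We use Duhamel's formula. Since the flow preserves the measure, the contributions of $\cG(0)$ and $r$ are bounded by $\mathcal E$.

All the estimates that follow also hold for derivatives in $(y,p)$. We have $P(s)=p+O(t-s)$ and $\mathcal U=I+O(t-s)$. In addition,
$$\frac d{ds}\Xi_s^{-1}(X(s))=(\nabla\Xi_s)^{-1}\big(v(P+U)-U\big)=P(s)+O(\eps).$$
Hence $X(s)=\Xi_s(y-(t-s)w)$, with $w=p+O(\eps+t-s)$. For small $T$ and $\eps$, the map $p\mapsto w$ is a diffeomorphism on a ball that contains all the supports.

After this change of variables, the contribution of $q$ is $K_a\widetilde q$, with the smooth amplitude
$$a=\chi\,\mathcal U(t,s)\,c(s,X(s),P(s))\,|\det\nabla_wp|.$$
The same is true for $q'$, and Lemma \ref{lem-K} gives \eqref{tr1}. Under the additional assumption,
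$$a=\chi(w)c^\natural(t,y,w)+(\eps+t-s)a',$$
with $a'$ smooth. Then \eqref{tr2} follows from Lemma \ref{lem-K} as well.
\end{proof}

\subsection{Representation of the moments}

Fix a multi-index $\alpha$ with $|\alpha|=n$, and let $u=\partial^\alpha\dv E=\eps^{-2}\partial^\alpha\rho$. We remove the free Langmuir oscillation from $\widetilde u$ by setting
$$u^{lin}=\cos(t/\eps)\,\widetilde u(0)+\eps\sin(t/\eps)\,\partial_t\widetilde u(0),\qquad z_\alpha=\widetilde u-u^{lin}.$$
Thus $z_\alpha$ and $\partial_tz_\alpha$ vanish at $t=0$. By \eqref{data}, the functions
$$\eps\widetilde u(0)=\partial^\alpha\dv V(0),\qquad \eps^2\partial_t\widetilde u(0)=(U\cdot\nabla\partial^\alpha\rho-\partial^\alpha\dv j)(0)$$
are bounded in $H^2$. Consequently,
\begin{equation}\label{bd-ulin}
\eps u^{lin}\ \text{ and }\ \int_0^tu^{lin}ds\ \text{ are bounded in }L^\infty_tH^2,\qquad \eps z_\alpha=O(Y).
\end{equation}
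For $|\beta|=n+2$ and a function $\chi$, we define
$$M^\beta_\chi=\int\chi(\xi-U)\,\partial_x^\beta f\,d\xi,\qquad \varsigma_\chi(t,y,\zeta)=\int\frac{\chi(w)\nabla_p\hn(t,y,w)}{\lambda+ik\cdot w}\,dw\in S^{-1}.$$

\begin{proposition}\label{prop-moments}
If $\chi=\chi(U,p)$ is bounded in $C^\infty_{loc}$, then $\eps M_\chi^\beta=O(Y)$. If $\chi(p)$ is a polynomial and $|\sigma|=2$, then
\begin{equation}\label{rep-M}
\widetilde{M}^{\alpha+\sigma}_\chi=\Op(\varsigma_\chi)\cdot\nabla\partial^\sigma(-\Delta)^{-1}z_\alpha+O(Y),
\end{equation}
where $(-\Delta)^{-1}$ vanishes on constants.
\end{proposition}

\begin{proof}
{\bf Step 1: the differentiated equation.}
Let $\cG$ collect all derivatives of $h$ in $(x,p)$ of orders $n+1$ and $n+2$. We differentiate the equation for $h$. In each of the resulting products, at most one factor has order above $n/2+3$, and the other factors are smooth. We sort the terms into three groups.
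\begin{itemize}
\item The commutator terms that contain a derivative of $h$ of order at least $n+1$ make up $\mathcal A\cG$.
\item The terms that contain a derivative of $\ba$ of order $n+2$ or $n+3$ are sources, with smooth coefficients.
\item The other terms make up $r$. They satisfy $\|r\|_{L^2}\lesssim1+\|\ba\|_{H^{n+1}}$, so that $\|r\|_{L^1_tL^2}\lesssim1$.
\end{itemize}
The order $n+3$ occurs only in the equations for $\partial_x^\beta h$ with $|\beta|=n+2$. By \eqref{def-X}, the corresponding source is
\begin{equation}\label{top-source}
\nabla_ph\cdot\big((v_l-U_l)\nabla\partial^\beta U_l+\nabla\partial^\beta\Theta\big).
\end{equation}

The derivatives of order $n+1$ solve a closed system of the same type, in which the sources have order $n+2$ in $\ba$. Applying \eqref{tr1} to the two systems, we get
\begin{equation}\label{crude}
\int\chi\,\partial_x^{\beta'}h\,dp=O(Y)\quad\text{if }|\beta'|=n+1,\qquad \eps\int\chi\,\partial_x^\beta h\,dp=O(Y)\quad\text{if }|\beta|=n+2.
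\end{equation}
We now expand $\partial_x^\beta[h(x,\xi-U)]$ by the chain rule, and move the derivatives in $p$ onto $\chi$. By \eqref{crude} and \eqref{boot},
\begin{equation}\label{chain}
M_\chi^\beta=\int\chi\,\partial_x^\beta h\,dp-\partial^\beta U\cdot\int\chi\nabla_ph\,dp+O(Y).
\end{equation}
This proves the first claim.

\medskip\noindent{\bf Step 2: the principal term.}
Let $\beta=\alpha+\sigma$ and $c=\chi(w)\nabla_p\hn(t,y,w)$. We apply \eqref{tr2} to the source \eqref{top-source}, using that $h-\hn$ and $v-U-p$ are smoothly $O(\eps)$. Write $\mQ U=\nabla\psi$, and set
$$\psi_\alpha=(\partial^\alpha\psi)\circ\Xi,\qquad \Theta_\alpha=(\partial^\alpha\Theta)\circ\Xi.$$
The contribution of $\mP U$ is $O(Y)$, by Lemma \ref{lem-K} and \eqref{bd-basic}. The three or four remaining derivatives in $x$ can be replaced by derivatives in $y$. Indeed, the error is bounded in $H^{-1}$ by $\eps\|\ba\|_{H^{n+2}}$. We obtain
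$$\Big(\int\chi\,\partial_x^\beta h\,dp\Big)\circ\Xi=K_c\cdot\nabla\partial^\sigma\Theta_\alpha+K_{cw_l}\cdot\nabla\partial^\sigma\partial_l\psi_\alpha+O(Y).$$

We apply \eqref{ibp} with $q=\nabla\partial^\sigma\psi_\alpha$. The term at time $0$ is $O(Y)$, by \eqref{data}. The term at time $t$ equals $(\partial^\beta U\cdot\int\chi\nabla_ph\,dp)\circ\Xi+O(Y)$, and it cancels the second term of \eqref{chain}. Thus
$$\widetilde M^\beta_\chi=K_c\cdot\nabla\partial^\sigma(\Theta_\alpha-\partial_t\psi_\alpha)+O(Y).$$

\medskip\noindent{\bf Step 3: return to the electric field.}
By \eqref{eq-fields}, $\mQ E=-\nabla\phi$ with $\phi=\Phi-\partial_t\psi$. Hence
$$\Theta_\alpha-\partial_t\psi_\alpha=(\partial^\alpha\phi+\ell)\circ\Xi,\qquad \ell=\tfrac12\partial^\alpha|U|^2-U\cdot\partial^\alpha U+U\cdot\partial^\alpha\mP U.$$
We have $\|\ell\|_{H^2}\lesssim1+\|U\|_{H^{n+1}}$, so that $\ell$ contributes $O(Y)$ by Lemma \ref{lem-K}. Since $\eps\|\partial^\alpha\phi\|_{H^2}\lesssim\|V\|_{H^{n+1}}$, we also have
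$$-\Delta_y\big[(\partial^\alpha\phi)\circ\Xi\big]=\widetilde u+O(Y).$$
The operator $K_c\cdot\nabla\partial^\sigma(-\Delta)^{-1}$ is bounded on $L^2_\gamma L^2$. This gives \eqref{rep-M} with $\widetilde u$ in place of $z_\alpha$. Finally, the contribution of $u^{lin}$ is $O(Y)$, by \eqref{ibp} applied to $q=\nabla\partial^\sigma\Delta^{-1}\int_0^tu^{lin}ds$ and by \eqref{bd-ulin}.
\end{proof}

Two traces of \eqref{rep-M} will be needed. An integration by parts gives $ik\cdot\varsigma_1=-|k|^2L$. Writing $a^2/(\lambda+a)=\lambda^2/(\lambda+a)+a-\lambda$ with $a=ik\cdot w$, we then find
\begin{equation}\label{traces}
\sum_l(ik_l)^2\,\frac{ik\cdot\varsigma_1}{|k|^2}=|k|^2L,\qquad \sum_{l,m}(ik_l)(ik_m)\,\frac{ik\cdot\varsigma_{p_lp_m}}{|k|^2}=\rho^\natural-\lambda^2L.
\end{equation}
Both right-hand sides vanish at $k=0$.

\begin{lemma}\label{lem-eqs}
The function $z_\alpha$ satisfies \eqref{two-eqs} with $\eta=\eps$ and $r_1,r_2=O(Y)$.
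\end{lemma}

\begin{proof}
We have $\eps^2\Delta u=\Delta\partial^\alpha\rho=\sum_lM_1^{\alpha+2e_l}$. Composing with $\Xi$ produces an error bounded by $\eps\|\rho\|_{H^{n+2}}$. The first equation then follows from \eqref{rep-M}, \eqref{traces} and \eqref{bd-ulin}.

For the second equation, let $\cD=\partial_t+U\cdot\nabla$, so that $\partial_t\widetilde q=(\cD q)\circ\Xi$. We have
$$\eps^2\cD^2u=\partial_t^2\partial^\alpha\rho-2U\cdot\nabla\partial^\alpha\dv j+U_lU_m\partial_{lm}\partial^\alpha\rho+(\cD U)\cdot\nabla\partial^\alpha\rho.$$
By \eqref{eq-fields}, \eqref{def-F} and the bound on $B$ in \eqref{bd-basic},
$$\partial_t^2\partial^\alpha\rho=-u+\partial^\alpha\dv F=-u+\partial^\alpha\dv\dv\Pi-V\cdot\nabla\partial^\alpha\dv V+O(Y).$$
Moreover $\cD U-E=U\cdot\nabla U-G$ is bounded, so that
$$(\cD U)\cdot\nabla\partial^\alpha\rho=V\cdot\nabla\partial^\alpha\dv V+O(Y).$$
The two terms of order $n+2$ in $V$ cancel, and we are left with
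$$\eps^2\cD^2u+u=\int(v_l-U_l)(v_m-U_m)\,\partial_{lm}\partial_x^\alpha f\,d\xi+O(Y)=\sum_{l,m}M_{p_lp_m}^{\alpha+e_l+e_m}+O(Y).$$
In the last step, the relativistic correction was bounded by the first claim of Proposition \ref{prop-moments}. Since $\eps^2\partial_t^2u^{lin}+u^{lin}=0$, the identities \eqref{rep-M} and \eqref{traces} give
$$\eps^2\partial_t^2z_\alpha+\Op(\lambda^2L)z_\alpha=(\rho^\natural-1)z_\alpha+O(Y).$$
The right side is $O(Y)$, by Proposition \ref{prop-ref} and \eqref{bd-ulin}. As $z_\alpha$ has zero Cauchy data, its extension by zero solves the same equations for $t<T$.
\end{proof}

\subsection{Bounds on the moments and on the electric field}

We can now prove the first statement of Theorem \ref{theo-main}. By Lemma \ref{lem-eqs} and Proposition \ref{prop-resolvent},
\begin{equation}\label{bd-z}
\eps\|z_\alpha^e\|_0+\|z_\alpha^e\|_{-1}\lesssim Y/\gamma,\qquad |\alpha|=n.
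\end{equation}
Using \eqref{bd-basic} for $\mP V$ and \eqref{bd-ulin}, we deduce
$$\|V\|_{L^2_\gamma H^{n+1}}\lesssim Y/\gamma+\sqrt T.$$

By causality, we may replace $z_\alpha$ by $z^e_\alpha$ in \eqref{rep-M}. With $q=\partial^\sigma(-\Delta)^{-1}z_\alpha^e$, the principal term there is
$$\Op(\varsigma_\chi)\cdot\nabla q=\dv\big(\Op(\varsigma_\chi)q\big)-\Op(\dv_y\varsigma_\chi)q.$$
It is bounded by $\|z^e_\alpha\|_{-1}$ in $L^2_\gamma H^{-1}$, and by $\|z^e_\alpha\|_0$ in $L^2_\gamma L^2$.

Let $|\beta|=n+2$. By \eqref{form-m} and Proposition \ref{prop-moments}, $\partial^\beta\bm$ is, up to $O(Y)$, a combination of the $M_\chi^\beta$ with $\chi$ polynomial. The coefficients are polynomials in $U$. Multiplication by $U$ and composition with $\Xi^{-1}$ are bounded on $H^{-1}$ and on $L^2$. Therefore
$$\partial^\beta\bm=A_\beta+O(Y),\qquad \|A_\beta\|_{L^2_\gamma H^{-1}}+\eps\|A_\beta\|_{L^2_\gamma L^2}\lesssim Y/\gamma.$$
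For every $N\ge1$, we have
$$\|\bm\|_{H^{n+1}}\lesssim\sum_{|\beta|=n+2}\|(N+|\nabla|)^{-1}\partial^\beta\bm\|_{L^2}+N^{n+1}\|\bm\|_{L^2}.$$
Collecting these bounds, we arrive at
$$Y\lesssim(\gamma^{-1}+N^{-1}+\eps)\,Y+N^{n+1}\sqrt T.$$

The quantity $Y$ is finite, since the solution lies in $H^{n+3}$. We fix $\gamma$ and $N$ large, and take $\eps$ small. Then $Y\lesssim\sqrt T$, and hence
$$\|(\bm,V)\|_{L^2(0,T;H^{n+1})}\le e^{\gamma T}Y\le\tfrac12$$
for small $T$. Together with Lemma \ref{lem-basic}, this improves \eqref{boot}. By continuity, \eqref{boot} holds on an interval $[0,T]$ independent of $\eps$, and \eqref{uniform} follows.

\section{Convergence}\label{sec-conv}

\subsection{The kinetic part}

Let $g$ be a smooth, compactly supported function on $[0,T]$ that solves the Vlasov equation in \eqref{def-hn} with some smooth fields $E^g,B^g$. We call $g$ a \emph{$\delta$-solution} if
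$$\sup_{[0,T]}\big\|\big(\rho[g]-1,\ E^g-\sE[g],\ B^g-\sB[g]\big)\big\|_{H^2}\le\delta.$$
By Proposition \ref{prop-ref}, the reference profile $\hn=h^{\natural,\eps}$ is an $O(\eps)$-solution.

\begin{proposition}\label{prop-diff}
Let $g$ be a $\delta$-solution. There is $T_2>0$ such that, for small $\eps$ and $t_0\in[0,T]$,
$$\sup_{[t_0,t_0+T_2]\cap[0,T]}\|g-\hn\|_{H^1}\lesssim\delta':=\delta+\eps+\|(g-\hn)(t_0)\|_{H^2}.$$
Here $T_2$ and the constant depend also on the smoothness and support bounds of $(g,E^g,B^g)$.
\end{proposition}

\begin{proof}
We take $t_0=0$, the general case being identical, and we work on an interval of length at most $T_2$ with $\gamma=\gamma_0$. Let $d=g-\hn$, and write
$$E^g-E^\natural=-\nabla\Psi+e,\qquad e=\mP(E^g-E^\natural),\qquad B'=B^g-B^\natural,\qquad z=-\Delta\Psi,$$
where $\Psi$ has mean zero. Then
\begin{equation}\label{eq-d}
\partial_td+p\cdot\nabla_xd+(E^g+p\times B^g)\cdot\nabla_pd=(\nabla\Psi-e-p\times B')\cdot\nabla_p\hn.
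\end{equation}
The definitions of $\sE$ and $\sB$ give, at each time,
\begin{equation}\label{bd-lower}
\|(e,B')\|_{H^1}+\|\Psi\|_{L^2}\lesssim\delta'+\|d\|_{L^2},\qquad \|z-\dv\dv\Sigma[d]\|_{L^2}\lesssim\delta'+\|d\|_{H^1}.
\end{equation}
The $H^1$ energy estimate for \eqref{eq-d} therefore yields
\begin{equation}\label{bd-d}
\|d\|_{L^\infty_tH^1}\lesssim\delta'+\sqrt{T_2}\,\|z\|_{L^2_{t,x}}.
\end{equation}

We apply the last statement of Lemma \ref{lem-transport} to the derivatives of $d$ of order at most two. The only sources of order three are $\nabla\partial^\sigma\Psi\cdot\nabla_p\hn$, with $|\sigma|=2$. For polynomial $\chi$, we obtain
$$\Big\|\partial^\sigma\!\int\chi d\,dp-\Op(\varsigma_\chi)\cdot\nabla\partial^\sigma(-\Delta)^{-1}z\Big\|_{L^2_{t,x}}\lesssim\delta'+\|(\Psi,e,B')\|_{L^2_tH^1}.$$
We take the two traces \eqref{traces}, and use $\|\Delta\rho[d]\|_{L^2}\lesssim\delta'$ and \eqref{bd-lower}. This shows that $z$ solves \eqref{two-eqs} with $\eta=0$ and
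$$\|(r_1,r_2)\|_{L^2_{t,x}}\lesssim\delta'+\eps\|z\|_{L^2_{t,x}}+\|\Psi\|_{L^2_tH^1}+\|d\|_{L^\infty_tH^1}.$$
Moreover, for every $\mu\in(0,1)$,
$$\|\Psi\|_{H^1}\lesssim\mu\|z\|_{L^2}+\mu^{-1}\|\Psi\|_{L^2}.$$
Proposition \ref{prop-resolvent}, together with \eqref{bd-lower} and \eqref{bd-d}, gives
$$\|z\|_{L^2_{t,x}}\lesssim\mu^{-1}\delta'+\big(\eps+\mu+\mu^{-1}\sqrt{T_2}\big)\|z\|_{L^2_{t,x}}.$$
We choose $\mu$ small and then $T_2$ small. Then $\|z\|_{L^2_{t,x}}\lesssim\delta'$, and \eqref{bd-d} concludes.
\end{proof}

We apply this with $g=h^{\natural,\eps'}$, whose bounds do not depend on $\eps'$, and we decrease $T$ so that $T\le T_2$. The family $h^{\natural,\eps}$ is then Cauchy. By Proposition \ref{prop-ref}, its limit $\sh$ satisfies
\begin{equation}\label{conv-h}
\sup_{[0,T]}\|h^\eps-\sh\|_{H^1}\lesssim\eps.
\end{equation}
By \eqref{boot}, $\sh$ is compactly supported and belongs to $L^\infty(0,T;H^n)$. By Lemma \ref{lem-average}, it solves \eqref{eMHD2} with its two constraints, and hence \eqref{eMHD}. Its initial data are given by \eqref{limit-data}.

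Any other solution $g$ in this class is a $0$-solution. If $g(t_0)=\sh(t_0)$, then $\|(g-h^{\natural,\eps})(t_0)\|_{H^2}\to0$ by interpolation. Letting $\eps\to0$ in Proposition \ref{prop-diff}, we find that $g=\sh$ up to time $t_0+T_2$. Uniqueness on $[0,T]$ follows by iteration.

\subsection{The oscillatory part}

The right side of \eqref{waves} contains first-order derivatives. We check that they cause no loss in $L^2$.

\begin{lemma}\label{lem-waves}
For $l=1,2$, let $Z_l$ be a smooth solution of \eqref{waves}, with a smooth field $\sB_l$ and an additional source $e_l$. Then
$$\frac d{dt}\|Z_1-Z_2\|_{L^2}^2\lesssim\|Z_1-Z_2\|_{L^2}^2+\|\sB_1-\sB_2\|_{H^2}^2+\|e_1-e_2\|_{L^2}^2.$$
\end{lemma}

\begin{proof}
The contributions of $\sB_1-\sB_2$ and $e_1-e_2$ are bounded directly, so we may assume that they vanish. Let $(U',V')$ and $(U,V)$ be the fields $(U_\theta,V_\theta)$ associated with $Z'=Z_1-Z_2$ and with $\frac12(Z_1+Z_2)$, respectively. Let $\cF'$ be the difference of the two values of $\cF_\theta$. Then
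$$\frac12\frac d{dt}\|Z'\|_{L^2}^2=-\Big\langle\int\cF'\cdot U'\,dx\Big\rangle,$$
and $\cF'$ is a first-order linear expression in $(U',V')$ with smooth coefficients.

Since $\|\mP U'\|_{H^1}\lesssim\|Z'\|_{L^2}$, every term that contains $\mP U'$ is $O(\|Z'\|_{L^2}^2)$, after an integration by parts if needed. Set $a=\mQ U'$ and $c=\mQ V'$. Up to terms of the same size, it remains to bound the mean of
$$\int\big(J\cdot\nabla a+J\dv a+U\dv a+\nabla(U\cdot a)-V\dv c\big)\cdot a\,dx.$$
For a gradient field, $a\dv a=\dv(a\otimes a)-\frac12\nabla|a|^2$. Hence $\int(q\cdot a)\dv a\,dx=O(\|a\|_{L^2}^2)$ for every smooth $q$, and the same holds for $c$. This takes care of the first four terms.

For the last term, \eqref{dtheta} gives $\partial_\theta U=V$, $\partial_\theta a=c$ and $\partial_\theta c=-a$. Thus
$$(V\cdot a)\dv c=\partial_\theta\big[(U\cdot a)\dv c\big]+(U\cdot a)\dv a-(U\cdot c)\dv c.$$
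The first term has mean zero, and the other two have just been bounded.
\end{proof}

We now complete the proof of Theorem \ref{theo-main}. By Lemma \ref{lem-average}, $Z^\eps$ differs by a smoothly $O(\eps)$ function from a solution of \eqref{waves} with data $\sZ_0$, field $\sB[h^\eps]$ and an $O(\eps)$ source. By \eqref{conv-h}, $\sB[h^\eps]-\sB=O(\eps)$ in $H^2$. Lemma \ref{lem-waves} and Gronwall's lemma show that $Z^\eps$ converges to the unique solution $\sZ\in L^\infty(0,T;H^n)$ of \eqref{waves}, and that
$$\sup_{[0,T]}\|Z^\eps-\sZ\|_{L^2}\lesssim\eps.$$
Finally, we have
$$\eps E^\eps+i\Omega U^\eps=e^{it\Omega/\eps}Z^\eps,\qquad B^\eps=b^\eps-\curl U^\eps,\qquad f^\eps=h^\eps(t,x,\xi-U^\eps),$$
and $b^\eps=\sB+O(\eps)$ by Lemma \ref{lem-average}. Together with \eqref{conv-h}, this gives \eqref{rate}. \qed

\appendix

\section{Averaging operators}\label{sec-K}

The following is a version of the averaging estimate of \cite{HKR}.

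\begin{lemma}\label{lem-K}
Let $T\le1$. Let $c(t,s,y,w)$ be supported in a fixed ball in $w$, with its derivatives in $(y,w)$ of order at most $7$ bounded uniformly in $(t,s)$. Then the operator \eqref{def-K} satisfies, uniformly in $\gamma\ge0$,
$$\|K_cq\|_{L^2_\gamma L^2}\lesssim\|q\|_{L^2_\gamma H^{-1}},\qquad \|K_{(t-s)c}\,q\|_{L^2_\gamma L^2}\lesssim\|q\|_{L^2_\gamma H^{-2}}.$$
\end{lemma}

\begin{proof}
Taking Fourier coefficients in $y$ and integrating by parts in $(y,w)$, we get
$$|\widehat{K_cq}(t,k)|\lesssim\sum_{k'}(1+|k-k'|)^{-4}\int_0^t(1+(t-s)|k'|)^{-3}\,|\widehat q(s,k')|\,ds.$$
For $l=0,1$, we have $\int_0^1s^l(1+s|k'|)^{-3}ds\lesssim(1+|k'|)^{-1-l}$. We conclude with Young's inequality, first in time and then in $k$.
\end{proof}

\section{Pseudodifferential calculus with a parameter}\label{sec-psi}

Let $\gamma\ge1$. For a function $u$ on $\RR\times\TT^3$, let $\widehat u_\gamma(\tau,k)$ be the Fourier transform of $e^{-\gamma t}u$. We set $\|u\|_s=\||\zeta|^s\widehat u_\gamma\|_{L^2}$, and we denote by $(\cdot,\cdot)_0$ the scalar product associated with $\|\cdot\|_0$. A symbol $a(t,y,\zeta)$ belongs to $S^m$ if
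$$|\partial_{t,y}^\alpha\partial_{\tau,k}^\beta a|\le C|\zeta|^{m-|\beta|},\qquad |\alpha|+|\beta|\le K,$$
uniformly in $\gamma$. The operator $\Op(a)$ is the standard quantization of $a$ conjugated by $e^{\gamma t}$, so that $\Op(\lambda)=\partial_t$. An operator has order $m$ if it is bounded from $\|\cdot\|_{s+m}$ to $\|\cdot\|_s$, uniformly in $\gamma$.

There is an absolute $K$ such that the following holds for $a\in S^m$ and $a'\in S^{m'}$, when all indices lie in $[-5,5]$.
\begin{itemize}
\item The operator $\Op(a)$ has order $m$.
\item The operator $\Op(a)\Op(a')-\Op(aa')$ has order $m+m'-1$.
\item (Sharp G\aa rding inequality.) If $\Re a\ge0$, then $\Re(\Op(a)u,u)_0\ge-C\|u\|_{(m-1)/2}^2$.
\end{itemize}
These are the results of \cite[Sections 18.5 and 18.6]{Hormander} for the metric $dt^2+dy^2+|\zeta|^{-2}(d\tau^2+dk^2)$, whose structure constants do not depend on $\gamma$. They pass to the torus by a partition of unity.

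Finally, suppose that $a$ is holomorphic in $\lambda$ for $\Re\lambda>0$. By the Paley-Wiener theorem, $\Op(a)$ is then independent of $\gamma$ and \emph{causal}: if $u$ vanishes for $t<t_0$, so does $\Op(a)u$.

\begin{thebibliography}{99}

\bibitem{Brenier} Y. Brenier. Convergence of the Vlasov-Poisson system to the incompressible Euler equations. \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{BMP} Y. Brenier, N. Mauser and M. Puel. Incompressible Euler and e-MHD as scaling limits of the Vlasov-Maxwell system. \emph{Commun. Math. Sci.} 1 (2003).

\bibitem{GIRR} A. Gagnebin, M. Iacobelli, A. Rege and S. Rossi. From relativistic Vlasov-Maxwell to electron-MHD in the quasineutral regime. arXiv:2505.11428.

\bibitem{Gre96} E. Grenier. Oscillations in quasineutral plasmas. \emph{Comm. Partial Differential Equations} 21 (1996).

\bibitem{Gre99} E. Grenier. Limite quasineutre en dimension 1. \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (1999).

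\bibitem{HK} D. Han-Kwan. On propagation of higher space regularity for nonlinear Vlasov equations. \emph{Anal. PDE} 12 (2019).

\bibitem{HKH} D. Han-Kwan and M. Hauray. Stability issues in the quasineutral limit of the one-dimensional Vlasov-Poisson equation. \emph{Comm. Math. Phys.} 334 (2015).

\bibitem{HKI} D. Han-Kwan and M. Iacobelli. Quasineutral limit for Vlasov-Poisson via Wasserstein stability estimates in higher dimension. \emph{J. Differential Equations} 263 (2017).

\bibitem{HKN} D. Han-Kwan and T. T. Nguyen. Nonlinear instability of Vlasov-Maxwell systems in the classical and quasineutral limits. \emph{SIAM J. Math. Anal.} 48 (2016).

\bibitem{HKNR} D. Han-Kwan, T. T. Nguyen and F. Rousset. Linear Landau damping for the Vlasov-Maxwell system in $\RR^3$. arXiv preprint, February 2024.

\bibitem{HKR} D. Han-Kwan and F. Rousset. Quasineutral limit for Vlasov-Poisson with Penrose stable data. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

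\bibitem{Hormander} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

\bibitem{Iac} M. Iacobelli. Quasineutral plasmas and the geometry of kinetic stability. arXiv:2605.28435.

\bibitem{Kreiss} H.-O. Kreiss. Initial boundary value problems for hyperbolic systems. \emph{Comm. Pure Appl. Math.} 23 (1970).

\bibitem{Masmoudi} N. Masmoudi. From Vlasov-Poisson system to the incompressible Euler system. \emph{Comm. Partial Differential Equations} 26 (2001).

\bibitem{Penrose} O. Penrose. Electrostatic instabilities of a uniform non-Maxwellian plasma. \emph{Phys. Fluids} 3 (1960).

\bibitem{PSR} M. Puel and L. Saint-Raymond. Quasineutral limit for the relativistic Vlasov-Maxwell system. \emph{Asymptot. Anal.} 40 (2004).

\bibitem{Schochet} S. Schochet. Fast singular limits of hyperbolic PDEs. \emph{J. Differential Equations} 114 (1994).

\bibitem{Wollman} S. Wollman. An existence and uniqueness theorem for the Vlasov-Maxwell system. \emph{Comm. Pure Appl. Math.} 37 (1984).

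\end{thebibliography}

\end{document}
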